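\documentclass[11pt]{amsart}
\usepackage[margin=.9in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgrad}{sgrad}
\DeclareMathOperator{\ind}{ind}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tG}{\widetilde{\mathcal{G}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\CH}{\widetilde{Ham}}
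\newcommand{\w}{\omega}
\newcommand{\e}{\epsilon}

\begin{document}
\title{Quasi-states, quasi-morphisms, and formal group laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A formal group law over a valuation ring determines a balancing condition on the points of a moment polytope. We prove that the toric fiber over every balanced point is superheavy for a stable Calabi quasi-morphism. The additive law accounts for all fibers found by bulk-deformed Landau--Ginzburg potentials. Other laws find more. For each $h\geq 1$ we exhibit a toric Fano manifold with a non-displaceable fiber at which no deformation of the potential has a critical point over any valued field, and which is balanced at height $h$ but at no smaller height. The quasi-morphisms come from a version of Givental's nonlinear Maslov index built on Morava $E$-theory, followed by symplectic reduction.
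\end{abstract}

\maketitle

\section{Introduction and Results}

\subsection{An overview and the main results}

Entov and Polterovich \cite{EP03,EP06,EP09} showed that a field summand in quantum homology produces a quasi-morphism and a symplectic quasi-state. Usher \cite{Ush11} and Fukaya--Oh--Ohta--Ono \cite{FOOO19} extended this to bulk deformations. On a toric manifold the outcome is controlled by the Landau--Ginzburg potential, whose critical points locate both the superheavy fibers of these quasi-states and the fibers with nonzero Floer cohomology \cite{FOOO10,FOOO11,FOOO19}. Borman \cite{Bor13} proved that quasi-states and quasi-morphisms pass to symplectic reductions, and so obtained whole intervals of superheavy fibers. In the other direction, probes \cite{McD11,ABM14} displace many of the remaining fibers, but not all of them.

This leaves a basic question: does the potential see every non-displaceable fiber? We show that it does not, whatever coefficients and bulk deformations one allows. The critical point equation is the additive member of a family of equations, one for each formal group law. All of them force superheaviness, and each height contributes new fibers.

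We first recall the terminology. A \emph{symplectic quasi-state} on a closed symplectic manifold $(M^{2n},\w)$ is a monotone functional $\zeta:C^\infty(M)\to\R$ with $\zeta(1)=1$ that is linear on Poisson commutative subspaces. A closed set $X$ is \emph{superheavy} for $\zeta$ if
\[
\min_X F\leq \zeta(F)\leq\max_X F\quad\mbox{for all $F\in C^\infty(M)$.}
\]
A \emph{homogeneous quasi-morphism} on a group is a real function $\mu$ such that $\mu(g^k)=k\mu(g)$ and $\mu(gg')-\mu(g)-\mu(g')$ is bounded. It is conjugation invariant and additive on commuting elements. On the universal cover $\CH(M,\w)$ of the Hamiltonian group one asks for two more properties.
\begin{itemize}
\item[(1)] \emph{Stability}: for Hamiltonians $F,G$ of mean zero,
\[
\mu(\phi_G)-\mu(\phi_F)\leq\vol(M)\int_0^1\max_M(F_t-G_t)\,dt .
\]
\item[(2)] \emph{Calabi property}: $\mu(\phi_F)=\int_0^1\int_M F_t\,\w^n dt$ if $F$ is supported in a displaceable open set.
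\end{itemize}
A stable $\mu$ has an associated symplectic quasi-state
\[
\zeta_\mu(F)=\frac{\int_M F\w^n-\mu(\phi_F)}{\vol(M)}.
\]
It is $Ham(M,\w)$-invariant, so its superheavy sets are non-displaceable.

\subsubsection{Balanced fibers are superheavy}

Let $(M^{2n},\w)$ be a closed symplectic toric manifold with moment polytope
\[
\Delta=\{u\in\R^n \mid \ell_j(u)=\langle u,\xi_j\rangle+c_j\geq0\mbox{ for } j=1,\dots,d\},
\]
where $\xi_j\in\Z^n$ are the primitive inward conormals of the facets. Write $L_u$ for the Lagrangian torus over an interior point $u$.

By a \emph{valued field} we mean a field $\Lambda$ that is complete for a non-Archimedean valuation $\nu:\Lambda\to\R\cup\{\infty\}$. Any characteristic and any scaling of $\nu$ is allowed. Put $\cO=\{\nu\geq0\}$ and $\fm=\{\nu>0\}$. A one-dimensional commutative formal group law $\Gamma$ over $\cO$ turns $\fm$ into an abelian group $\Gamma(\fm)$. We call an interior point $u$, or the fiber $L_u$, \emph{$\Gamma$-balanced} if there are $x_1,\dots,x_d\in\fm$ with
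\begin{equation}\label{e:bal}
\nu(x_j)=\ell_j(u)\quad\mbox{and}\quad \sum_{j=1}^d x_j\otimes\xi_j=0\ \mbox{ in }\ \Gamma(\fm)\otimes_\Z\Z^n .
\end{equation}

\begin{theorem}\label{t:main}
Suppose $u$ is $\Gamma$-balanced for some formal group law $\Gamma$ over the valuation ring of some valued field. Then there is a stable homogeneous quasi-morphism with the Calabi property
\[
\mu_u:\CH(M,\w)\to\R
\]
such that $L_u$ is superheavy for the associated symplectic quasi-state $\zeta_u$. The fiber $L_u$ is neither displaceable nor stably displaceable.
\end{theorem}

The proof is in Section~\ref{s:main}, and it uses no holomorphic curves. Evaluating on functions of the moment map shows that the $\mu_u$ for distinct points $u$ are linearly independent.

\begin{example}\label{ex:add}
Call a \emph{potential at $u$} any function on $(\cO^\times)^n$ of the form
\[
y\mapsto\mathcal W(T_1y^{\xi_1},\dots,T_dy^{\xi_d}),\qquad \nu(T_j)=\ell_j(u),
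\]
where $\mathcal W\in\cO[[X_1,\dots,X_d]]$ and the coefficient of each linear monomial $X_j$ is a unit. The bulk-deformed potentials of Fukaya--Oh--Ohta--Ono have this form over the complex Novikov field \cite[Sections 3 and 11]{FOOO11}, \cite{FOOO16}. The values $x_j$ of $X_j\,\partial\mathcal W/\partial X_j$ have valuation $\ell_j(u)$, and at a critical point $\sum x_j\xi_j=0$. So if some potential at $u$ has a critical point, degenerate or not, then $u$ is balanced for the additive law $x+y$ and Theorem~\ref{t:main} applies.
\end{example}

\subsubsection{An interval of fibers between two critical points}

For $m\geq3$ let $X_m$ be the $2m$-dimensional toric manifold whose polytope, in coordinates $(u_1,\dots,u_{m-1},s)$, is given by
\begin{equation}\label{e:Xm}
\ell_j=u_j\ \ (j<m),\qquad \ell_m=1+2s-\sum_{j<m}u_j,\qquad \ell_{m+1}=s,\qquad \ell_{m+2}=3-s .
\end{equation}
It is the projective completion of the degree two line bundle over $\CP^{m-1}$, and it is Fano. For $0<s<3$ let $L(s)$ be the fiber with last coordinate $s$ and $\ell_1=\dots=\ell_m$.

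\begin{theorem}\label{t:interval}
The non-displaceable Lagrangian toric fibers of $X_m$ are exactly the $L(s)$ with
\[
\tfrac1{m-2}\leq s\leq\tfrac{3m-1}{m+2}.
\]
Each is superheavy for a stable Calabi quasi-morphism. Over fields of residue characteristic zero only the two endpoints are balanced.
\end{theorem}

So the complex potential already misses fibers in dimension six. These fibers are still balanced for the additive law, over $2$-adic fields in which $\nu(2)$ is determined by $s$.

\subsubsection{Every height gives new fibers}

A field has only one value of $\nu(2)$, so the additive law cannot balance two factors that ask for different values. A law of larger height has more parameters. Here the \emph{height} of $\Gamma$ is the height of its reduction to $\cO/\fm$, taken to be $0$ in residue characteristic zero.

\begin{theorem}\label{t:height}
Let $h\geq1$, $m>5\cdot2^h$, and $2>s_1>\dots>s_h>\frac32$. There is an $s_0\in(2,3)$ such that the fiber
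\[
L=L(s_0)\times L(s_1)\times\dots\times L(s_h)\subset (X_m)^{h+1}
\]
is balanced for a formal group law of height $h$. Hence $L$ is superheavy for a stable Calabi quasi-morphism and is not stably displaceable. It is not balanced for any law of height less than $h$, nor for the additive law over any valued field. In particular no potential at $L$ has a critical point over any valued field.
\end{theorem}

Theorems~\ref{t:interval} and \ref{t:height} are proved in Section~\ref{s:ex}. When $h=1$ one can use the law $x+y+xy$ of complex $K$-theory. An explicit instance is $L(\frac{55}{26})\times L(\frac74)\subset X_{11}\times X_{11}$.

\begin{corollary}
The bulk-deformed Floer cohomology of $L$ over the Novikov field, in the sense of \cite{FOOO11}, vanishes for every bulk class and bounding cochain. The quasi-state for which $L$ is superheavy differs from every spectral quasi-state of \cite{FOOO19}.
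\end{corollary}

\begin{proof}
This Floer cohomology is nonzero only at critical points of the potential \cite{FOOO11,FOOO16}. For each spectral quasi-state $\zeta$ there is a fiber $L'$, lying at a critical point, with $\zeta(F)\geq\min_{L'}F$ for all $F$ \cite[Section 23]{FOOO19}. Since $L'$ is disjoint from $L$, the fiber $L$ is not superheavy for $\zeta$.
\end{proof}

We do not prove a converse to Theorem~\ref{t:main}. It is an open question whether a fiber that is balanced for no formal group law must be stably displaceable.

\subsection{Notation and conventions}

We define $\sgrad F$ by $\w(\sgrad F,\cdot)=-dF$, circle actions have period one, and $\vol(M)=\int_M\w^n$. The flow of $F$ is $\phi^t_F$ and its class in the universal cover is $\phi_F$. The product $\phi^t_F\phi^t_G$ is generated by $(F\#G)_t=F_t+G_t\circ(\phi^t_F)^{-1}$. A compact set $X\subset M$ is \emph{stably displaceable} if its product with the zero section is displaceable in $M\times T^*S^1$.

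The unit sphere of a unitary representation $W$ is $\Sp(W)$. For a formal group law we write $+_\Gamma$ for the sum and $[k](y)$ for the $k$-fold sum. We use freely that $\nu(x+_\Gamma y)\geq\min(\nu(x),\nu(y))$, with equality if $\nu(x)\neq\nu(y)$. Inversion, and isomorphisms of formal group laws over $\cO$, preserve $\nu$.

\subsection{Earlier work and the origin of the method}

Our generating functions and the proof of quasi-additivity come from Givental's nonlinear Maslov index \cite{Giv90}; see also \cite{The98,GKPS21}. That construction rests on the cohomological index of Fadell--Rabinowitz \cite{FR78}. Givental used torus-equivariant generating functions for toric manifolds in \cite{Giv95}, and Ben Simon \cite{BS07} extracted a Calabi quasi-morphism on $\CP^n$ from the nonlinear Maslov index. The descent to $M$ in Section~\ref{s:red} is Borman's reduction argument \cite{Bor13}, in a homogeneous setting close to that of Borman--Zapolsky \cite{BZ15}.

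Indices defined by generalized cohomology theories are classical in equivariant critical point theory \cite{Bar93}. Our treatment of pencils of Hermitian forms follows the method of \cite{AL12}, and action functionals that depend on the average of a Hamiltonian appear in \cite{Fra21}. The tropical description of the critical points of bulk-deformed potentials is due to \cite{FOOO11,KLS19}. Kawamoto--Shelukhin \cite{KS23} showed that spectral quasi-morphisms depend on the characteristic. Morava $K$-theory was brought into Floer theory in \cite{AB21,AMS21}, with applications to fixed points and Hamiltonian fibrations. We know of no earlier case in which a generalized cohomology theory detects a non-displaceable toric fiber that ordinary cohomology misses.

The new ingredient is a real-valued index for torus actions. It is obtained by base change of Morava $E$-theory to a discrete valuation ring, at the level of spectra. This makes it exactly additive under joins, which takes the place of the field summand.

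\section{Proving Theorem~\ref{t:main}}\label{s:main}

Throughout this section $u$ is a balanced point, $\ell_j=\ell_j(u)$, $\ell=(\ell_1,\dots,\ell_d)$, and $D=\sum\ell_j$.

We use Delzant's presentation of $M$. Let $V=\C^d$ with $\w(z,z')=\operatorname{Im}\sum\bar z_jz_j'$ and moment map
\[
P(z)=(\pi|z_1|^2,\dots,\pi|z_d|^2).
\]
Let $K$ be the kernel of the map $\T^d\to\T^n$ given by $e_j\mapsto\xi_j$. It is a torus, and its moment map $\Phi$ is a linear function of $P$. Then $M=Z/K$, where $Z=\Phi^{-1}(c)$ is the level set containing $P^{-1}(\ell)$, and $L_u=P^{-1}(\ell)/K$.

Let $\chi_j$ be the character by which $K$ acts on the $j$th coordinate line $\C_j$. The character group $\widehat K$ is generated by the $\chi_j$ subject to $\sum\chi_j\otimes\xi_j=0$. So \eqref{e:bal} says that there is a homomorphism
\begin{equation}\label{e:hom}
x:\widehat K\to\Gamma(\fm)\quad\mbox{with}\quad \nu(x(\chi_j))=\ell_j .
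\end{equation}
Number the facets so that the last $n$ meet at a vertex. Then $\chi_1,\dots,\chi_{d-n}$ is a basis of $\widehat K$.

By a \emph{representation} we mean a unitary representation $W\cong\bigoplus\C_j^{n_j}$ of $K$. We set $\ell(W)=\sum n_j\ell_j$, which is well defined by \eqref{e:hom}. A function $S:W\to\R$ is \emph{conical} if it is continuous, $K$-invariant, and satisfies $S(tw)=t^2S(w)$ for $t>0$. Sets such as $\{S>0\}$ are understood to lie in $\Sp(W)$. The formal group law enters only through the next lemma, whose proof is in Section~\ref{s:index}.

\begin{lemma}\label{l:index}
One can assign a real number $\ind S$ to every conical function so that:
\begin{itemize}
\item[(1)] If there is a $K$-map $\{S>0\}\to\{S'>0\}$, then $\ind S\leq\ind S'$.
\item[(2)] If $S$ is a Hermitian form whose positive eigenspaces span $W_+$, then $\ind S=\ell(W_+)$.
\item[(3)] $\ind(S\oplus S')=\ind S+\ind S'$.
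\item[(4)] If $S_0,S_1,B$ are invariant Hermitian forms on $W$ and $B$ is positive definite, then
\[
\ind\max(S_0,S_1)\leq\max_{0\leq s\leq1}\ind\big((1-s)S_0+sS_1+B\big).
\]
\end{itemize}
\end{lemma}

Let $\cH$ be the space of time-dependent conical functions on $V$ that are smooth on $[0,1]\times(V\setminus0)$. Their flows are $K$-equivariant, commute with positive scaling, and preserve $\Phi$. Let $\cG$ be the group of time-one maps. Let $\tG$ be the group of smooth paths in $\cG$ from the identity, up to homotopy with fixed endpoints. In Sections~\ref{s:gf} and \ref{s:toric} we derive the following from Lemma~\ref{l:index}.

\begin{proposition}\label{p:mu}
There is a homogeneous quasi-morphism $\mu:\tG\to\R$ such that:
\begin{itemize}
\item[(1)] If $H\leq H'$, then $\mu(\phi_H)\leq\mu(\phi_{H'})$.
\item[(2)] If $H$ is supported in a closed cone $A$ and $\psi(A)\cap A=\{0\}$ for some $\psi\in\cG$, then $\mu(\phi_H)=0$.
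\item[(3)] If $g$ is smooth and homogeneous of degree one on $\R^d_{\geq0}\setminus0$, then $\mu(\phi_{g\circ P})=g(\ell)$.
\end{itemize}
\end{proposition}

\subsection{Theorem~\ref{t:main} by reduction}\label{s:red}

Since $\Delta$ is compact, the $\xi_j$ satisfy a linear relation with positive coefficients. Hence $\Phi$ has a component $r$ that is a positive definite Hermitian form, and we scale it so that $r=1$ on $Z$.

Each $H\in\cH$ restricts on $Z$ to the pullback of a Hamiltonian $H^M$ on $M$. The flow of $H$ preserves $Z$ and covers the flow of $H^M$, so $(H\#H')^M=H^M\#H'^M$. Every Hamiltonian $F$ on $M$ has a lift $H$ with $H^M=F$, depending linearly on $F$. To get one, extend from $Z$ over an invariant tubular neighborhood in the ellipsoid $\{r=1\}$, cut off, and extend by homogeneity.

\begin{proof}[Proof that $\mu$ descends to a stable quasi-morphism]
We claim that
\begin{equation}\label{e:stab}
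\mu(\phi_H)-\mu(\phi_{H'})\leq\int_0^1\max_M(H^M_t-H'^M_t)\,dt .
\end{equation}
The conical function $b=|\Phi-rc|^2/r$ is nonnegative, and on $\{r=1\}$ it vanishes exactly along $Z$. Let $a(t)$ be smooth and strictly larger than the integrand in \eqref{e:stab}. By compactness $H\leq H'+a(t)r+Cb$ for some constant $C$. The functions $r$ and $b$ depend only on $\Phi$, so they Poisson commute with everything in $\cH$. On $P^{-1}(\ell)$ they take the values $1$ and $0$. Parts (1) and (3) of Proposition~\ref{p:mu} now give $\mu(\phi_H)\leq\mu(\phi_{H'})+\int a\,dt$, which proves \eqref{e:stab}.

It follows that $\kappa(F)=\mu(\phi_H)$ does not depend on the lift $H$ of $F$, and that $\kappa(F+a(t))=\kappa(F)+\int a\,dt$. Moreover $\kappa$ is a homogeneous quasi-morphism for the product $\#$.

Suppose that mean zero Hamiltonians $F^s$, $0\leq s\leq 1$, generate a homotopy with fixed endpoints. For any family of Hamiltonians, the path $s\mapsto\phi^1_{F^s}$ is generated by the $G_s$ given by
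\begin{equation}\label{e:var}
G_s\circ\phi^1_{F^s}=\int_0^1(\partial_sF^s_t)\circ\phi^t_{F^s}\,dt .
\end{equation}
In our case $G_s$ is constant and has mean zero, so it vanishes. Now apply \eqref{e:var} to a smooth family of lifts $H^s$. We see that $s\mapsto\phi^1_{H^s}$ is generated by an element $G'\in\cH$ that vanishes on $Z$. Then $\phi_{H^1}=\phi_{G'}\phi_{H^0}$ in $\tG$ and $\mu(\phi_{G'})=0$. So $|\kappa(F^1)-\kappa(F^0)|$ is at most the defect of $\mu$. The same bound holds for all $\#$-powers, and hence $\kappa(F^1)=\kappa(F^0)$.

We may therefore define a homogeneous quasi-morphism on $\CH(M,\w)$ by
\[
\mu_u(\phi_F)=-\vol(M)\,\kappa(F)\quad\mbox{for $F$ of mean zero.}
\]
It is stable by \eqref{e:stab}, and its quasi-state is $\zeta_u(F)=\kappa(F)$.
\end{proof}

\begin{proof}[Proof of the remaining properties]
Let $F$ be supported in a compact set that is displaced by a Hamiltonian diffeomorphism of $M$, and lift that diffeomorphism to $\psi\in\cG$. Then $\psi$ preserves $\{r=1\}$ and displaces the preimage of the set in $Z$. So it also displaces a closed invariant neighborhood of that preimage in $\{r=1\}$. Choose a lift of $F$ supported in the cone over this neighborhood. Proposition~\ref{p:mu}(2) gives $\kappa(F)=0$, which after normalizing $F$ is the Calabi property.

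If $f\in C^\infty(\Delta)$ is viewed as a function on $M$, then $\zeta_u(f)=f(u)$ by Proposition~\ref{p:mu}(3). Every $F\in C^\infty(M)$ lies below such an $f$ with $f(u)$ arbitrarily close to $\max_{L_u}F$. Thus $\zeta_u(F)\leq\max_{L_u}F$. Applying this to $-F$ as well shows that $L_u$ is superheavy.

Finally, a stable displacement of $L_u$ would displace the product of $L_u$ and the equator in $M\times S^2$ for every sufficiently large sphere. For a sphere of area $2k\ell_1$ with $k$ a positive integer, this product is balanced: assign $x_1^k$ to both new facets. So it is non-displaceable.
\end{proof}

\subsection{Generating functions and the construction of $\mu$}\label{s:gf}

We need three simple facts, which are proved in Section~\ref{s:simple}.

\begin{lemma}\label{l:simple}\hfill
\begin{itemize}
\item[(1)] If $S$ is conical on $W'\oplus W''$, then $0\leq\ind S-\ind S|_{W'}\leq\ell(W'')$.
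\item[(2)] The index is constant along any continuous path of conical functions that have Lipschitz gradient and no critical point other than $0$.
\item[(3)] If $\psi\in\cG$, then for almost every $\theta$ the map $e^{i\theta}\psi$ has no fixed point other than $0$.
\end{itemize}
\end{lemma}

A \emph{letter} is a conical function $f$ on $V$, smooth off the origin, whose Hessian has norm less than $2$. The maps $w\mapsto w\pm\frac12\sgrad f(w)$ are then invertible, and
\[
\psi_f\big(w-\tfrac12\sgrad f(w)\big)=w+\tfrac12\sgrad f(w)
\]
defines an element $\psi_f\in\cG$. We use two standard facts \cite{Giv90,The98,GKPS21}. First, $\psi_f$ determines $f$ smoothly, and every element of $\cG$ that is $C^1$-close to the identity on $\Sp(V)$ has this form. Second, for a smooth path of letters $f_s$ the Hamiltonian $H_s$ of $\psi_{f_s}$ satisfies the Hamilton--Jacobi equation
\begin{equation}\label{e:HJ}
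H_s\big(w+\tfrac12\sgrad f_s(w)\big)=\partial_sf_s(w).
\end{equation}

To a word $\sigma=(f_1,\dots,f_N)$ we attach the conical function on $V^N$
\[
S_\sigma(v_1,\dots,v_N)=\sum_{j=1}^N\Big(f_j(w_j)-\tfrac12\,\w(v_{j-1},v_j)\Big),\qquad v_0=v_N,\quad w_j=\tfrac12(v_{j-1}+v_j),
\]
and the number
\[
I(\sigma)=\ind S_\sigma-\tfrac12ND .
\]
One has $dS_\sigma=\sum\w(v_j-v_{j-1}-\sgrad f_j(w_j),\,dw_j)$. If $N$ is odd, the $w_j$ are linear coordinates on $V^N$. In that case critical points are the sequences with $v_j=\psi_{f_j}(v_{j-1})$, and they correspond to fixed points of $\psi_\sigma=\psi_{f_N}\cdots\psi_{f_1}$.

Let $S_\sigma^\circ$ be the restriction of $S_\sigma$ to $\{v_0=0\}$. For a concatenation $\sigma\sigma'$, the restriction of $S_{\sigma\sigma'}$ to $\{v_0=v_N=0\}$ is $S^\circ_\sigma\oplus S^\circ_{\sigma'}$. By Lemmas~\ref{l:index}(3) and \ref{l:simple}(1), both $\ind S_{\sigma\sigma'}$ and $\ind S_\sigma+\ind S_{\sigma'}$ exceed $\ind S^\circ_\sigma+\ind S^\circ_{\sigma'}$ by an amount in $[0,2D]$. Therefore
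\begin{equation}\label{e:qa}
|I(\sigma\sigma')-I(\sigma)-I(\sigma')|\leq2D .
\end{equation}

Next consider a letter $f=\langle\eta,P\rangle$ with $\eta\in\R^d$, repeated $N$ times. The Hermitian form $S_{f^N}$ is diagonalized by the modes $v_j=e^{2\pi ijk/N}e_a$, where $e_a$ is a coordinate vector and $-N/2<k\leq N/2$. Its value on such a mode is
\[
N\Big(\pi\eta_a\cos^2\tfrac{\pi k}N-\sin\tfrac{\pi k}N\cos\tfrac{\pi k}N\Big).
\]
This is positive exactly when $-N/2<k<N\theta_a$, where $\theta_a=\frac1\pi\arctan(\pi\eta_a)$. By Lemma~\ref{l:index}(2),
\begin{equation}\label{e:lin}
|I(f^N)-N\langle\theta,\ell\rangle|\leq D .
\end{equation}
Note that $\psi_f$ is the time-one map of $\langle\theta,P\rangle$.

Write $a\approx a'$ if $|a-a'|$ is at most a universal multiple of $D$. Then $I(0^N)\approx0$ by \eqref{e:lin}, and $I\approx0$ on words of length one. By \eqref{e:qa}, appending any number of zeros and one further letter changes $I$ by an amount $\approx0$.

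\begin{proof}[Construction of $\mu$]
Let $\gamma:[0,1]\to\cG$ be a path from the identity. Choose $\delta>0$ so that $\gamma(t')\gamma(t)^{-1}$ has the form $\psi_f$ whenever $0\leq t'-t\leq\delta$. A partition $0=t_0\leq\dots\leq t_N=1$ of mesh at most $\delta$ gives a word $\sigma$ with $\psi_{f_j}=\gamma(t_j)\gamma(t_{j-1})^{-1}$. We call such words \emph{adapted} to $\gamma$.

Let $\sigma_0$ and $\sigma_1$ be adapted to homotopic paths with endpoint $\psi$. After padding with zeros to a large common even length, they are joined by a path of words $\sigma_s$ with $\psi_{\sigma_s}=\psi$. Indeed, partitions with a given number of steps and a given bound on the mesh form a convex set, and a fine enough partition works throughout the homotopy.

By Lemma~\ref{l:simple}(3) there is a small multiple $\rho$ of $|w|^2$ such that $\psi_\rho\psi$ has no nonzero fixed point. Lemma~\ref{l:simple}(2) shows that $I(\sigma_s\rho)$ is constant, so $I(\sigma_0)\approx I(\sigma_1)$.

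Thus $I$ is a function on $\tG$ up to bounded error. Concatenating sufficiently fine adapted words gives a word adapted to the concatenated path, so \eqref{e:qa} shows that this function is a quasi-morphism. Let $\mu$ be its homogenization. Then $\mu(\gamma)\approx I(\sigma)$ for every word $\sigma$ adapted to $\gamma$.
\end{proof}

\begin{proof}[Proof of parts (1) and (2) of Proposition~\ref{p:mu}]
If $H\geq0$, then by \eqref{e:HJ} the letters of an adapted word $\sigma$ are nonnegative. Hence $\mu(\phi_H)\approx I(\sigma)\geq I(0^N)\approx0$. If $H\leq H'$, then $\phi_H^{-1}\phi_{H'}$ has a nonnegative Hamiltonian, so $\mu(\phi_{H'})-\mu(\phi_H)$ is bounded below by a universal multiple of $-D$. The same applies to the $k$-fold concatenations of the two flows. Dividing by $k$ and letting $k\to\infty$ proves (1).

For (2), Lemma~\ref{l:simple}(3) lets us compose $\psi$ with a small rotation so that it has no nonzero fixed point and still satisfies $\psi(A)\cap A=\{0\}$. The flow of $H$ preserves $A$ and is the identity outside $A$. So no $\psi\phi^s_H$ has a nonzero fixed point. Using one partition, choose words $\sigma_s$ adapted to the paths $t\mapsto\phi_H^{st}$. Choose $\sigma'$ with $\psi_{\sigma'}=\psi$ and with $\sigma_s\sigma'$ of odd length. Then $I(\sigma_s\sigma')$ is constant, and so $\mu(\phi_H)\approx I(\sigma_1)\approx I(\sigma_0)\approx0$. This also holds for all powers of $\phi_H$, and therefore $\mu(\phi_H)=0$.
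\end{proof}

\subsection{The value of $\mu$ on toric Hamiltonians}\label{s:toric}

For a letter $f$ let $\widetilde\psi_f\in\tG$ be the class of $s\mapsto\psi_{sf}$. If the Hessian of $f$ is small, then $f^N$ is adapted to the $N$-fold concatenation of this path, so
\begin{equation}\label{e:lim}
\mu(\widetilde\psi_f)=\lim_{N\to\infty}I(f^N)/N .
\end{equation}

\begin{proof}[Proof of part (3) of Proposition~\ref{p:mu}]
The functional $g\mapsto\mu(\phi_{g\circ P})$ is additive, because these flows commute, and it is monotone. So it is integration against a positive measure on the standard simplex in $\R^d_{\geq0}$. By \eqref{e:lin} and \eqref{e:lim} the total mass is $D$. We must show that the measure is supported at $\ell/D$. For this it suffices to prove that
\begin{equation}\label{e:goal}
\mu(\phi_{g\circ P})\leq0\quad\mbox{whenever $g\leq\max(\lambda,0)$ for a linear function $\lambda$ with $\lambda(\ell)=0$,}
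\end{equation}
since then every such half-space $\{\lambda>0\}$ has measure zero.

Let $\tau>0$ be small, put $f=\tau\,g\circ P$, and let $N$ be even. Choose a small multiple $\rho$ of $|w|^2$ so that $S_{f^N\rho}$ has no nonzero critical point. We deform this function to one that involves only the sum of the actions:
\[
S^s=S_{0^N\rho}+(1-s)\,\tau\sum_{j=1}^Ng(P(w_j))+s\,\tau\,g\Big(\sum_{j=1}^NP(w_j)\Big),\qquad S^0=S_{f^N\rho}.
\]

We claim that no $S^s$ has a nonzero critical point. Let $v$ be a critical point. If $w_1=\dots=w_N=0$, the critical point equations give $v_j=v_{j-1}$ for $j\leq N$, so $v=0$. Otherwise let $\eta$ be the gradient of $g$ at $\sum P(w_j)$. It is bounded independently of $N$ and $v$, so for small $\tau$
\[
f'=(1-s)f+s\tau\langle\eta,P\rangle
\]
is a $\T^d$-invariant letter. The critical point equations say that $v_j=\psi_{f'}(v_{j-1})$ for $j\leq N$.

Each coordinate of $\sgrad f'(w)$ is an imaginary multiple of the same coordinate of $w$. Hence $\psi_{f'}$ preserves $P$, and $v_0,\dots,v_N$ lie on a single $\T^d$-orbit. Since $w_j$ is a $\T^d$-equivariant function of $v_{j-1}$, the vectors $P(w_1),\dots,P(w_N)$ are equal. By homogeneity $\eta$ is the gradient of $g$ at each of them, so $\sgrad f'(w_j)=\sgrad f(w_j)$. Thus $v$ is a nonzero critical point of $S^0$, which is impossible. This proves the claim.

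By Lemma~\ref{l:simple}(2) we get $\ind S_{f^N\rho}=\ind S^1$. The assumption on $g$ bounds $S^1$ by the maximum of two Hermitian forms:
\[
S^1\leq\max\big(S_{0^N\rho},\ S_{(\tau\lambda\circ P)^N\rho}\big).
\]
Apply Lemma~\ref{l:index}(4) with $B=\tau^2\sum_{j=1}^{N+1}|w_j|^2$, which is positive definite because $N+1$ is odd. This gives
\[
I(f^N\rho)\leq\max_{0\leq s\leq1}I(f_s^N\rho'),\qquad f_s=s\tau\,\lambda\circ P+\tau^2|w|^2,\quad \rho'=\rho+\tau^2|w|^2 .
\]
The vector $\theta$ attached to $f_s$ in \eqref{e:lin} satisfies $\langle\theta,\ell\rangle=s\tau\lambda(\ell)+O(\tau^2)=O(\tau^2)$, uniformly in $s$. Dividing by $N$ and using \eqref{e:lim}, we find $\mu(\widetilde\psi_f)\leq O(\tau^2)$.

On the other hand, by \eqref{e:HJ} the Hamiltonian of $s\mapsto\psi_{sf}$ is at least $f-O(\tau^2)|z|^2$. By monotonicity $\tau\,\mu(\phi_{g\circ P})\leq\mu(\widetilde\psi_f)+O(\tau^2)\leq O(\tau^2)$. Letting $\tau\to0$ proves \eqref{e:goal}.
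\end{proof}

\subsection{Morava $E$-theory and the proof of Lemma~\ref{l:index}}\label{s:index}

Lemma~\ref{l:index} concerns only the characters $\chi_j$ and a vector $\ell\in\R^d_{>0}$ satisfying \eqref{e:hom}. It does not involve the polytope. We first prove it under the assumption
\begin{equation}\label{e:dvr}
\mbox{$\cO$ is a discrete valuation ring with finite residue field $k$, and $\Gamma$ has finite height $h$.}
\end{equation}
We use three results from the literature.
\begin{itemize}
\item[(a)] There is a complex orientable $E_\infty$-ring spectrum $E$ with
\[
\pi_*E=\mathbb W(k)[[t_1,\dots,t_{h-1}]][\beta^{\pm1}],\qquad\deg\beta=2,
\]
whose formal group law over $\pi_0E$ is the universal deformation of the reduction of $\Gamma$. Here $\mathbb W(k)$ is the ring of Witt vectors. In particular some local homomorphism $\pi_0E\to\cO$, inducing the identity on $k$, carries this law to one isomorphic to $\Gamma$ \cite{LT66,GH04}.
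\item[(b)] The quotient of an $E_\infty$-ring spectrum $R$ with even homotopy groups by a regular sequence in $\pi_*R$ admits the structure of an associative $R$-algebra \cite[Section 3]{Ang08}.
\item[(c)] A compact smooth $K$-manifold, possibly with boundary, is a finite $K$-CW complex \cite{Ill83}.
\end{itemize}
By (a) we may assume that $\Gamma$ is the image of the law of $E$. Call a $K$-space \emph{finite} if it is $K$-homotopy equivalent to a finite $K$-CW complex. By (c), products and joins of finite $K$-spaces are finite.

\begin{proof}[Construction of the index]
For a finite $K$-space $X$ with homotopy quotient $X_{hK}$, let $C(X)$ be the $E_\infty$-ring of $E$-valued cochains on $X_{hK}\times\CP^\infty$. Put $R=C(\mathrm{pt})$. Then $R$ is even and
\[
\pi_0R=\pi_0E\,[[y_1,\dots,y_{d-n},t]],
\]
where $y_j$ is the Euler class of $\chi_j$ and $t$ comes from $\CP^\infty$.

Extend $\pi_0E\to\cO$ to $\pi_0R$ by sending $y_j$ to $x(\chi_j)$ and $t$ to a uniformizer $\varpi$. Euler classes of line bundles add by the formal group law, so the Euler class of every $\chi\in\widehat K$ goes to $x(\chi)$. The variable $t$ is there to make the map surjective. The kernel of a surjection between regular local rings is generated by a regular sequence. So (b) provides an associative $R$-algebra $\bO$ with $\pi_*\bO=\cO[\beta^{\pm1}]$.

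Define a cohomology theory and an index on finite $K$-spaces by
\[
\mathsf h^*(X)=\pi_{-*}\big(\bO\otimes_RC(X)\big),\qquad
\ind X=\min\{\nu(a)\mid a\in\ker(\cO\to \mathsf h^0(X))\}\in[0,\infty].
\]
A $K$-map $X\to Y$ gives $\ind X\leq\ind Y$. The Euler class of a representation $W$ maps to a nonzero element $e\in\cO$ with $\nu(e)=\ell(W)$. So the Gysin sequence gives
\begin{equation}\label{e:sphere}
\mathsf h^0(\Sp(W))=\cO/e,\qquad \mathsf h^{-1}(\Sp(W))=0,\qquad\ind\Sp(W)=\ell(W).
\end{equation}
For a conical function $S$ on $W$, let $\ind S$ be the supremum of $\ind X$ over finite $K$-CW complexes $X$ admitting a $K$-map to $\{S>0\}$. It lies in $[0,\ell(W)]$. Part (1) of the lemma is immediate. Part (2) holds because $\{S>0\}$ deformation retracts equivariantly onto $\Sp(W_+)$.
\end{proof}

\begin{proof}[Proof that the index is additive under joins]
First we check that the K\"unneth map
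\[
C(X)\otimes_RC(Y)\to C(X\times Y)
\]
is an equivalence. If $X$ is the unit circle of a character, this follows from the Thom isomorphism, since both sides are the cofiber of the Euler class acting on $C(Y)$. Every orbit of the torus $K$ is a product of such circles. The general case follows by induction on cells. The same induction shows that $\mathsf h^*(X)$ is finitely generated over $\cO[\beta^{\pm1}]$.

Let $a_X:\widetilde C(X)\to R$ be the fiber of $R\to C(X)$. Then $\ind X$ is the valuation of the ideal in $\cO$ that is the image of $\pi_0(\bO\otimes_Ra_X)$. The join $X*Y$ is the homotopy pushout of $X\leftarrow X\times Y\to Y$. So the K\"unneth equivalence identifies $a_{X*Y}$ with $a_X\otimes_Ra_Y$.

Consider the right $\bO$-module $Q=\widetilde C(X)\otimes_R\bO$ and the left $\bO$-module $Q'=\bO\otimes_R\widetilde C(Y)$, with their maps to $\bO$. Then $\bO\otimes_Ra_{X*Y}$ is the induced map $Q\otimes_\bO Q'\to\bO$.

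Since $\cO$ is a discrete valuation ring, $\pi_*Q$ is a finite sum of cyclic modules. A generator of a free summand is represented by a map from a shift of $\bO$. A generator of order $\varpi^j$ is represented by a map from a shift of the cofiber $\bO/\varpi^j$. The sum of these maps is an isomorphism on homotopy groups. So $Q$ is the sum of a free module and shifts of such cofibers, and the same holds for $Q'$.

Any summand of $Q\otimes_\bO Q'$ that involves a cofiber has torsion homotopy groups, and these map to zero in $\pi_*\bO$. On the product of the free parts, the image is the product of the two ideals. Therefore
\begin{equation}\label{e:join}
\ind(X*Y)=\ind X+\ind Y .\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of parts (3) and (4)]
Maps $X\to\{S>0\}$ and $X'\to\{S'>0\}$ give a map $X*X'\to\{S\oplus S'>0\}$. By \eqref{e:join} this proves one inequality in (3).

For the other, let a finite complex $Y$ map to $\{S\oplus S'>0\}$. There is an $\e>0$ with $\max(S(w),S'(w'))>\e$ for all $(w,w')$ in the image. Choose compact invariant codimension zero submanifolds $X$ and $X'$ with $\{S\geq\e\}\subset X\subset\{S>0\}$ and $\{S'\geq\e\}\subset X'\subset\{S'>0\}$. Send $(w,w')$ to the point of $X*X'$ given by $w/|w|$ and $w'/|w'|$, with weights proportional to the positive parts $(S(w)-\e)_+$ and $(S'(w')-\e)_+$. This is a $K$-map $Y\to X*X'$, so $\ind Y\leq\ind S+\ind S'$.

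For (4), write $S_s=(1-s)S_0+sS_1$ and work on $\Sp(W)$. Choose $\e>0$ with $2\e<B$, and a partition $0=s_0<\dots<s_q=1$ with $|S_{s_i}-S_{s_{i-1}}|\leq\e$. Put
\[
A_i=\{S_{s_i}+2\e\geq0\},\qquad A_i'=\{S_{s_i}+\e\geq0\}\subset A_{i-1}\cap A_i .
\]
Each of these sets deformation retracts equivariantly onto the sphere of a subrepresentation, and $\ind A_i\leq\ind(S_{s_i}+B)$. Form the chain of mapping cylinders
\[
T=\bigcup_{i=0}^q\{s_i\}\times A_i\ \cup\ \bigcup_{i=1}^q[s_{i-1},s_i]\times A_i' .
\]
By \eqref{e:sphere} we have $\mathsf h^{-1}(A'_i)=0$. The Mayer--Vietoris sequence then shows that $\mathsf h^0(T)\to\prod \mathsf h^0(A_i)$ is injective. Hence $\ind T=\max_i\ind A_i$.

On $\{\max(S_0,S_1)>0\}$ the invariant function $s(w)=S_1(w)_+/(S_0(w)_++S_1(w)_+)$ satisfies $S_{s(w)}(w)>0$. So $w\mapsto(s(w),w)$ is a $K$-map from this set to $T$, and (4) follows.
\end{proof}

\begin{proof}[Removing the assumption \eqref{e:dvr}]
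If the lemma holds for a sequence of vectors converging to $\ell$, then it holds for $\ell$: take the limit of the indices along a non-principal ultrafilter. Part (4) survives because $W$ has only finitely many isomorphism types of subrepresentations. So it suffices to approximate $\ell$ by vectors that come from data satisfying \eqref{e:dvr}.

Suppose first that the residue characteristic is $p>0$. Then $\Lambda$ contains a copy $\Lambda_0$ of $\Q_p$ or $\F_p((T))$, and after rescaling $\nu$ and $\ell$ we may assume $\nu(\Lambda_0^\times)=\Z$. By Lazard's theorem \cite[Appendix A2]{Rav86}, the universal formal group law is defined over $\Z[a_1,a_2,\dots]$, and its terms of degree at most $N$ involve only $a_1,\dots,a_{N-1}$. Choose $N$ with $N\min\ell_j>2\max\ell_j$.

Each $x(\chi_j)$ is a universal power series in the elements $y_i=x(\chi_i)$, $i\leq d-n$. Let $Q_j\in\Z[a_1,\dots,a_{N-1},y]$ be its part of degree at most $N$ in $y$. Thus $Q_i=y_i$ for $i\leq d-n$. By the choice of $N$, the given law and the given $y$ satisfy $\nu(Q_j)=\ell_j$. Conversely, for any law and any $y$ with all $\nu(Q_j)$ close to $\ell_j$, we have $\nu(x(\chi_j))=\nu(Q_j)$.

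Choose rational numbers $\alpha_j<\ell_j<\alpha_j'$ close to $\ell_j$. The inequalities $\alpha_j\leq\nu(Q_j)\leq\alpha'_j$ define an affinoid subdomain of the closed unit polydisc over $\Lambda_0$ with coordinates $(a_1,\dots,a_{N-1},y)$. It has a $\Lambda$-point, so its affinoid algebra is nonzero. Hence it has a point in a finite extension of $\Lambda_0$ \cite[Section 6.1.2]{BGR84}.

It remains to choose the $a_i$ with $i\geq N$. Fix a power $q=p^h>N$. Changing $a_{q-1}$ by one changes the coefficient of $y^q$ in $[p](y)$ by a $p$-adic unit. So we can make that coefficient a unit, and then the law has finite height. This gives the required approximation.

Now suppose that the residue characteristic is zero. Then $\Q\subset\cO$, so $\Gamma$ is isomorphic to the additive law and we may assume $\sum x_j\xi_j=0$. Fix one of the values $t$ taken by the $\ell_j$. Project this relation modulo the rational span of the $\xi_j$ with $\ell_j<t$, divide by an element of valuation $t$, and reduce modulo $\fm$. We obtain a relation with nonzero coefficients among the images of the $\xi_j$ with $\ell_j=t$. These images are rational vectors, so there is such a relation over $\Q$. Hence there is an integer relation $\sum c^t_j\xi_j=0$ with $c_j^t\neq0$ when $\ell_j=t$ and $c_j^t=0$ when $\ell_j>t$.

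Take a prime $p$ dividing none of the nonzero $c_j^t$, and a valued field of characteristic $p$ containing elements $T_t$ of valuation $t$. The elements $\sum_tc_j^tT_t$ satisfy \eqref{e:bal} for the additive law. So we are back in the first case.
\end{proof}

\subsection{Proof of Lemma~\ref{l:simple}}\label{s:simple}

\begin{proof}
(1) The lower bound comes from the inclusion. After normalizing lengths, $(w',w'')\mapsto(S(w',0)_+\,w',\,w'')$ is a $K$-map from $\{S>0\}$ to $\{S|_{W'}\oplus|w''|^2>0\}$. The upper bound now follows from parts (1)--(3) of Lemma~\ref{l:index}.

(2) Let $S$ be one of the functions on the path. By Euler's identity, $0$ is a regular value of $S$ on the sphere. So for some $\delta>0$ the gradient flow on the sphere, which is equivariant, carries $\{S>-\delta\}$ into $\{S>\delta\}$. Hence every conical function that is within $\delta$ of $S$ on the sphere has the same index as $S$.

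(3) Put $q(z,\theta)=\w(z,e^{i\theta}\psi(z))$, and suppose $z\neq0$ is fixed by $\psi'=e^{i\theta}\psi$. At this point $q=0$ and $\partial_\theta q=|z|^2$. Homogeneity gives $d\psi'_z(z)=z$, and $\psi'$ is symplectic, so $d_zq(v)=\w(v,z)+\w(z,v)=0$. Thus near $(z,\theta)$ the set $\{q=0\}$ is a smooth hypersurface, and the coordinate $\theta$ on it has a critical point at $(z,\theta)$. Sard's theorem finishes the proof.
\end{proof}

\section{Proving Theorem~\ref{t:interval} and Theorem~\ref{t:height}}\label{s:ex}

For the polytope \eqref{e:Xm}, the equation in \eqref{e:bal} reads
\begin{equation}\label{e:rel}
x_1=\dots=x_m=y\quad\mbox{and}\quad x_{m+2}=[2](y)+_\Gamma x_{m+1}.
\end{equation}
At $L(s)$ the required valuations are
\[
\nu(y)=a(s):=\frac{1+2s}m,\qquad \nu(x_{m+1})=s,\qquad\nu(x_{m+2})=3-s .
\]
Put $b(s)=\min(s,3-s)$. Enlarging $\Lambda$ preserves both balancing and height, so we may take it algebraically closed with value group $\R$. Then for $s\neq\frac32$,
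\begin{equation}\label{e:crit}
\mbox{$L(s)$ is $\Gamma$-balanced}\iff\mbox{some $y$ has $\nu(y)=a(s)$ and $\nu([2](y))=b(s)$.}
\end{equation}
For $s=\frac32$ the right side is still sufficient, since the residue field is infinite. A product of fibers is $\Gamma$-balanced exactly when each factor is.

\subsection{The fibers of $X_m$}

Write $s_-=\frac1{m-2}$ and $s_+=\frac{3m-1}{m+2}$, so that $s_-<\frac32<s_+$. We have $a(s)\leq b(s)$ exactly on $[s_-,s_+]$, with equality only at the endpoints.

\begin{proof}[Proof of Theorem~\ref{t:interval}]
For $s\in[s_-,s_+]$ choose a valued field with $\nu(2)=b(s)-a(s)$. Then $L(s)$ is balanced for the additive law, and Theorem~\ref{t:main} applies. In residue characteristic zero $\nu([2](y))=\nu(y)$ for every law. So there the endpoints are balanced, while \eqref{e:rel} has no solution when $a(s)<b(s)$.

It remains to displace the other fibers. Since $\chi_1=\dots=\chi_m$, the group $U(m)$ acts on $X_m$ by Hamiltonian diffeomorphisms. A transposition displaces any fiber for which $\ell_1,\dots,\ell_m$ are not all equal.

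For the remaining $L(s)$ we use McDuff's lemma \cite[Lemma 2.4]{McD11}. Take a segment that crosses $\Delta$, starting in the relative interior of the $j$th facet, in an integral direction $\lambda$ with $\langle\lambda,\xi_j\rangle=1$. The lemma says that the fibers over its interior points less than halfway along are displaceable.

In the direction $(1,0,\dots,0,1)$ the functions $\ell_1,\ell_m,\ell_{m+1}$ have slope $1$, the function $\ell_{m+2}$ has slope $-1$, and the others are constant. So from the point below $L(s)$ this line extends a distance $\min(a(s),s)$ backward and $3-s$ forward. If $s<s_-$, then $s<a(s)$ and $s<3-s$, and the lemma applies from the facet $\ell_{m+1}=0$. If $s>s_+$, then $3-s<\min(a(s),s)$, and it applies from the facet $\ell_{m+2}=0$.
\end{proof}

\subsection{Using points of order two to prove Theorem~\ref{t:height}}

Write $[2](y)=\sum_{k\geq1} c_ky^k$, and for $a>0$ put
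\[
\varphi(a)=\min_k\big(\nu(c_k)+ka\big).
\]
Unless $[2](y)$ is identically zero, $\varphi$ is increasing, concave and piecewise linear. We use two standard facts about Newton polygons. If $\nu(y)$ is not a corner of $\varphi$, then $\nu([2](y))=\varphi(\nu(y))$. The corners of $\varphi$ are exactly the valuations of the nonzero roots in $\fm$. Both facts hold for any nonzero power series over $\cO$.

\begin{proof}[Proof of Theorem~\ref{t:height}]
Put $a_j=a(s_j)$ and $b_j=3-s_j$. Then $\frac5m>a_1>\dots>a_h$, and $b_j>1$ for $1\leq j\leq h$.

Let $\Lambda$ be an extension of $\Q_2$ as above, with $\nu(2)=\sum_{j=1}^h2^{j-1}a_j$. Choose $v_0=2,v_1,\dots,v_{h-1},v_h=1$ in $\cO$ with
\[
\nu(v_{j-1})-\nu(v_j)=2^{j-1}a_j .
\]
Take the $2$-typical law whose Araki parameters are $v_1,\dots,v_h,0,0,\dots$ \cite[Appendix A2.2]{Rav86}. It satisfies
\[
[2](y)=v_0y+_\Gamma v_1y^2+_\Gamma\dots+_\Gamma v_hy^{2^h}.
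\]
This law has height $h$, and $\varphi(a)=\min_j(\nu(v_j)+2^ja)$. The corners of $\varphi$ are exactly $a_1,\dots,a_h$. Since $m>5\cdot2^h$,
\begin{equation}\label{e:small}
\varphi(a)\leq2^ha<1\quad\mbox{for $a\leq\tfrac5m$.}
\end{equation}

Let $1\leq j\leq h$ and pick $z\in\cO$ with $\nu(z)=b_j$. The function attached to the series $[2](y)-z$ is $\min(\varphi,b_j)$, and by \eqref{e:small} it still has a corner at $a_j$. So $[2](y)=z$ has a solution with $\nu(y)=a_j$. By \eqref{e:crit} the fiber $L(s_j)$ is $\Gamma$-balanced.

At $s=2$ we have $\varphi(a(s))<1=b(s)$. At $s=s_+>2$ we have $\varphi(a(s))>a(s)=b(s)$. Choose $s_0\in(2,s_+)$ with $\varphi(a(s_0))=b(s_0)$. Since $a(s_0)>a_1$ is not a corner, \eqref{e:crit} shows that $L(s_0)$ is $\Gamma$-balanced too. Hence so is $L$, and Theorem~\ref{t:main} applies.

Conversely, suppose that $L$ is balanced for some law $\Gamma'$, with associated function $\varphi'$. Since $b_1>a_1$, the map $[2]$ does not preserve valuations, so the residue characteristic is $2$. By \eqref{e:crit}, for each $0\leq j\leq h$ either $a(s_j)$ is a corner of $\varphi'$ or $\varphi'(a(s_j))=3-s_j$. The function $\varphi'(a(s))$ increases and $3-s$ decreases, so the second alternative holds for at most one $j$. Therefore $\varphi'$ has at least $h\geq1$ corners.

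For the additive law $[2](y)=2y$ and there are no corners, so $\Gamma'$ is not additive. By Example~\ref{ex:add}, no potential at $L$ has a critical point.

Finally suppose that $\Gamma'$ has finite height $h'$. By Weierstrass preparation $[2]$ has at most $2^{h'}$ roots in $\fm$, and under $+_{\Gamma'}$ they form a vector space over $\F_2$. Nonzero roots with distinct valuations are linearly independent. So $\varphi'$ has at most $h'$ corners, and $h'\geq h$.
\end{proof}

\end{document}
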